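\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lem]{Example}
\newtheorem{question}[lem]{Question}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Linear subspaces and the higher characteristic varieties\\
of complex hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $q$-th cohomology of an arrangement complement, with
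coefficients in a rank one local system over any field, is supported on linear
subspaces along which the local system ramifies in rank bounded by a function of
$q$. For characters whose support has rank at least $42$, this gives a
combinatorial formula for the second twisted Betti number. In particular, the
second Betti number of the Milnor fiber is combinatorially determined for every
arrangement of rank at least $42$. A pair of arrangements of ten hyperplanes in
$\C^4$ shows that, in small rank, the second characteristic variety is not
combinatorially determined.
\end{abstract}

\section{Introduction}

Let $\A$ be a central arrangement of $n$ hyperplanes in $V=\C^\ell$, with
complement $X=X(\A)$, and let $\kk$ be a field. A character
$t=(t_H)\in(\kk^*)^n$ defines a rank one local system $\kk_t$ on $X$. The
characteristic varieties of $\A$ are the sets
\[
V^q_d(\A)=\{t\mid \dim H^q(X,\kk_t)\ge d\}.
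\]
For $\kk=\C$, the components through the identity can be read off the
intersection lattice \cite{CO}. Suciu \cite{Su} discovered positive-dimensional
components which miss the identity, and asked whether translated components are
combinatorial as well. The closely related question for the Betti numbers of the
Milnor fiber concerns the characters with all $t_H$ equal.

Most of what is known concerns $q=1$. There, positive-dimensional components
come from pencils \cite{Ar}, those through the identity come from multinets
\cite{FY}, and multinets exist only in bounded rank \cite{PY}. For the Milnor
fiber in degree one, see \cite{PS,XYZ}. In higher degrees, the main general
results are nonresonance criteria, such as those of \cite{Li,CDO}. They give
conditions for vanishing, but do not describe the cohomology when it is nonzero.
Our main theorem gives such a description.

The \emph{support} of $t$ is $\supp t=\{H\mid t_H\neq1\}$. Let $\rho(t)$ be its
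rank. If a linear subspace $\Lambda\subseteq V$ meets $X$, then $\kk_t$
restricts on $\Lambda\cap X$ to the local system of a character $t^\Lambda$. The
value of $t^\Lambda$ at a hyperplane $H'\subset\Lambda$ is the product of the
$t_H$ with $H\cap\Lambda=H'$. These products may equal $1$, so $\rho(t^\Lambda)$
can be far smaller than $\rho(t)$. Set
\[
C(q)=q+(2\kappa+1)\binom{q+1}{2},
\]
where $\kappa=2$ if $\A$ is defined over $\R$, and $\kappa=6$ otherwise. Thus
$C(2)$ is $17$ or $41$.

\begin{mthm}\label{thm:support}
For every $\A$, $t$ and $q$, there are finitely many linear subspaces
$\Lambda_i\subseteq V$ meeting $X$, of codimensions $c_i\le q/2$, such that
\[
\rho(t^{\Lambda_i})\le C(q-2c_i)
\]
and every class in $H^q(X,\kk_t)$ restricts to zero on
$X\setminus\bigcup_i\Lambda_i$.
\end{mthm}

For $q=1$, this says that a character with nonzero cohomology has support of
bounded rank. For $q\ge2$ that is false (Example~\ref{ex:pairs}), and the theorem
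says that linear subspaces account for all of the failure. It applies equally to
components through the identity, translated components, and isolated points.

In degree two we obtain an exact formula. A \emph{cone partition} of a subset
$S\subseteq\A$ is a partition of $S$ into blocks of rank $2$, such that the union
of any two blocks has rank $3$, and no hyperplane of $\A$ lies in the matroid
closure of every block. This notion depends only on the lattice of $\A$.

\begin{mthm}\label{thm:two}
If $\rho(t)>C(2)$, then $\dim H^2(X,\kk_t)$ is the number of cone partitions of
$\supp t$ for which the product of the $t_H$ over each block is $1$.
\end{mthm}

Hence all the varieties $V^2_d(\A)$, translated components included, are
combinatorially determined away from the coordinate subtori of rank at most
$41$.

\begin{mcor}\label{cor:milnor}
Let $\A$ have rank at least $42$, or at least $18$ if $\A$ is real. Let $F$ be
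its Milnor fiber and $U=\PP(X)$. The characteristic polynomial of the monodromy
on $H^2(F,\C)$ is
\[
(x-1)^{b_2(U)}\prod_{\mathsf P}\frac{x^{g(\mathsf P)}-1}{x-1},
\]
where $\mathsf P$ runs over the cone partitions of $\A$, and $g(\mathsf P)$ is
the greatest common divisor of the block sizes. In particular, $b_2(F)$ is
determined by the intersection lattice.
\end{mcor}

Some hypothesis on the rank is needed in Theorem~\ref{thm:two}. In
Example~\ref{ex:ten} we give two rational arrangements in $\C^4$ with the same
lattice and different $V^2_1$. We do not settle Suciu's question in degree one;
see \cite{Su2} for its present state.

Several ideas in the proof come from earlier work. Using the Lefschetz theorem to
detect a class near a flat goes back to Libgober \cite{Li}. Passing to a flat of
small codimension and then applying a Sylvester--Gallai theorem is the strategy
of Kayal--Saraf \cite{KS} and Saxena--Seshadhri \cite{SS} for identities among
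products of linear forms. The induction on supports is a linear version of the
coniveau method \cite{BO}. The Sylvester--Gallai theorem we need is due to Hansen
and Bonnice--Edelstein over $\R$ \cite{Ha,BE}. Over $\C$, the results of
\cite{DSW,GK} give it with an exponential bound. We include a short proof with a
linear bound, by an extremal choice of basis in the spirit of \cite{EPS}.

\section{Characters and generic cohomology}

\subsection{Conventions}
Fix a countable field $K\subset\C$ over which $\A$ is defined, with $K\subset\R$
in the real case. Unless stated otherwise, subspaces and hyperplanes are linear
and defined over $K$. We extend $t$ by $1$ to all hyperplanes of $V$. Then
$\kk_t$ is defined on $X(\B)$ for every arrangement $\B\supseteq\supp t$, by
restriction from $X(\supp t)$. For a subspace $Y$, let $t_Y$ be the character on
$V/Y$ given by the values of $t$ on the hyperplanes containing $Y$.

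\subsection{Deleting hyperplanes}
Let $T$ be an open subset of an affine space, let $L$ be a local system on $T$,
and let $\iota\colon T'\to T$ be the complement of finitely many affine
hyperplanes. By Brieskorn's lemma \cite{OT}, the sheaf $R^c\iota_*\iota^*L$ is a
direct sum of copies of the sheaves $L|_{\Lambda\cap T}$, where $\Lambda$ runs
over the codimension $c$ intersections of these hyperplanes. The Leray spectral
sequence therefore reads
\begin{equation}\label{eq:leray}
E_2^{j,c}=\bigoplus_{\codim\Lambda=c}H^j(\Lambda\cap T,L)^{\oplus|\mu(\Lambda)|}
\ \Longrightarrow\ H^{j+c}(T',L).
\end{equation}
When the hyperplanes cross normally, $d_2$ is the alternating sum of Gysin maps.

\subsection{Generic cohomology and germs}\label{subsec:germs}
Define
\[
G^q(V,t)=\varinjlim_{\B}H^q(X(\B),\kk_t),
\]
the limit being over all finite arrangements $\B\supseteq\supp t$. Let
$j_\B\colon X(\B)\to V$ be the inclusion, and consider the sheaves
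$\G^q=\varinjlim_\B R^qj_{\B*}\kk_t$ on $V$.

For $y\in V$, let $\langle y\rangle$ be the smallest subspace defined over $K$
which contains $y$. Since $K$ is countable, every subspace is of this form. If
$Y=\langle y\rangle$, the hyperplanes through $y$ are exactly those containing
$Y$. Intersecting with a small ball around $y$, we get
\begin{equation}\label{eq:stalk}
\G^q_y\cong G^q(V/Y,t_Y).
\end{equation}
A class $\xi\in G^q(V,t)$ defines a section of $\G^q$, with germs $\xi_y$.

\begin{lem}\label{lem:closed}
If $\xi_y\ne0$, then $G^q(V/Z,t_Z)\ne0$ for every subspace
$Z\subseteq\langle y\rangle$.
\end{lem}

\begin{proof}
Represent $\xi$ on some $X(\B_0)$, and let $\B\supseteq\B_0$. The sheaf
$R^qj_{\B*}\kk_t$ is locally constant along the strata of $\B$, which are
connected. So the support of the section $\xi$ is a closed union of strata. It
contains $y$, and hence $\langle y\rangle$. As this holds for all such $\B$, we
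have $\xi_z\ne0$ for all $z\in\langle y\rangle$. Now apply \eqref{eq:stalk}.
\end{proof}

\section{Warm-up examples}

\begin{example}\label{ex:d4}
The reflection arrangement of type $\mathrm D_4$ maps to
$\PP^1\setminus\{0,1,\infty\}$, by means of the identity
\[
(x_1^2-x_2^2)(x_3^2-x_4^2)-(x_1^2-x_3^2)(x_2^2-x_4^2)
+(x_1^2-x_4^2)(x_2^2-x_3^2)=0.
\]
The cyclic triple cover of $\PP^1$ branched at these points is an elliptic curve.
Its holomorphic $1$-form pulls back to a class in $H^1(X,\C_t)$, with
$\rho(t)=4$. On the product of $q$ copies we get a class given by a nonzero
holomorphic $q$-form on a smooth compactification of a finite cover. By Hodge
theory, this class is nonzero on every Zariski open set. So no function smaller
than $4q$ can replace $C(q)$ in Theorem~\ref{thm:support}.
\end{example}

\begin{example}\label{ex:pairs}
Let $\A$ be defined by $\prod_{i=1}^s y_i(y_i+x)$, with $s\ge2$. Let $t$ take the
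value $\tau\ne1$ on each $y_i$ and $\tau^{-1}$ on each $y_i+x$. Then
$\rho(t)=s+1$, but $t^\Lambda=1$ for $\Lambda=\{x=0\}$. We have
$X\setminus\Lambda\cong\C^*\times(\C\setminus\{0,-1\})^s$, so
$H^1(X\setminus\Lambda,\kk_t)=0$ by the K\"unneth formula. Hence the Gysin map
$H^0(\Lambda\cap X,\kk_t)\to H^2(X,\kk_t)$ is injective, and $t\in V^2_1(\A)$
however large $s$ is. The pairs $\{y_i,y_i+x\}$ form a cone partition.
\end{example}

\section{Linear supports}

\subsection{Independent flats}

\begin{lem}\label{lem:sg}
Let $S$ be a finite set of nonzero, pairwise non-proportional vectors spanning a
vector space $E$ over $\R$ or $\C$. Let $\kappa=2$ or $\kappa=6$, respectively.
There is a basis $B\subseteq S$ which is a disjoint union of $\kappa$ sets, none
of which spans any further element of $S$.
\end{lem}

\begin{proof}
Choose $\phi\in E^*$ vanishing nowhere on $S$, and rescale the vectors so that
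$\phi=1$ on $S$. In the complex case, divide $\C$ into six open sectors
$\Gamma_k$ of angle $\pi/3$, with unit bisectors $\omega_k$. In the real case,
use the two open half-lines, with $\omega_k=\pm1$. Put
$\Phi(z)=\max_k\re(\bar\omega_kz)$. Then $\Phi(z)=\re(\bar\omega_kz)$ exactly
when $z$ is in the closure of $\Gamma_k$.

Choose $u\in E$ whose coordinates in every basis contained in $S$ lie in
$\bigcup_k\Gamma_k$. Among these bases, choose $B$ so that the expansion
$u=\sum_{v\in B}z_vv$ has $\sum\Phi(z_v)$ maximal. Put
$I_k=\{v\in B\mid z_v\in\Gamma_k\}$.

Suppose $w\in S\setminus I_k$ lies in the span of $I_k$. Let
$D\subseteq I_k\cup\{w\}$ be the resulting circuit, with relation
$\sum_{v\in D}a_vv=0$. It has at least three elements. For $i\in D$, let
$z^{(i)}$ be the coordinate vector of $u$ in the basis
$(B\cup\{w\})\setminus\{i\}$, with $z^{(i)}_i=0$. Thus $z^{(w)}=z$. Any two of
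these vectors differ by a multiple of $a$, and $\sum a_v=0$. Therefore they agree
outside $D$, and
\[
\sum_{v\in D}\Phi(z^{(i)}_v)\ \ge\ \re\Big(\bar\omega_k\sum_{v\in D}z^{(i)}_v\Big)
=\re\Big(\bar\omega_k\sum_{v\in D}z_v\Big)=\sum_{v\in D}\Phi(z_v).
\]
By maximality, equality holds. So $z^{(i)}_j\in\Gamma_k$ for all distinct
$i,j\in D$.

The entries $i$ and $j$ of $z^{(i)}-z^{(j)}$ give
$z^{(i)}_j/z^{(j)}_i=-a_j/a_i$. For three distinct elements $i,j,l\in D$, it
follows that
\[
\frac{z^{(i)}_j}{z^{(j)}_i}\cdot\frac{z^{(j)}_l}{z^{(l)}_j}\cdot
\frac{z^{(l)}_i}{z^{(i)}_l}=-1.
\]
This is impossible, because each factor has argument in $(-\pi/3,\pi/3)$.
\end{proof}

\subsection{Products of punctured lines}

\begin{lem}\label{lem:product}
Let $P_1,\dots,P_s\subset\C$ be finite and nonempty. Let $L_i$ be a rank one
local system on $\C\setminus P_i$, with nontrivial monodromy around each point of
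$P_i$. Put $T=\prod(\C\setminus P_i)$ and $L=L_1\boxtimes\dots\boxtimes L_s$. If
$T'\subseteq T$ is the complement of finitely many complex affine hyperplanes,
then $H^q(T',L)=0$ for $2q<s$.
\end{lem}

\begin{proof}
We first decompose $\C$ into convex cells, none containing a real line, with
vertex set exactly $P_i$. After a rotation, the points of $P_i$ have distinct
real parts. Draw the vertical line through each point, join consecutive points by
segments, and add an outward horizontal ray at the first and at the last point.

For an open cell $\sigma$ of dimension $1$ or $2$, let $M_\sigma$ be the constant
sheaf on its closure with stalk $H^0(\sigma,L_i^\vee)$. Parallel transport and
incidence signs define a complex of sheaves on $\C$, in degrees $0$ and $1$:
\[
\bigoplus_{\dim\sigma=2}M_\sigma\longrightarrow\bigoplus_{\dim\sigma=1}M_\sigma .
\]
Off $P_i$ it is a resolution of $L_i^\vee$. Its stalk at a point of $P_i$ is the
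cellular chain complex of a small circle with coefficients in $L_i^\vee$, which
is acyclic. So the complex resolves the extension of $L_i^\vee$ by zero.

Take the external tensor product of these complexes, and restrict it to an affine
subspace $\Lambda\subseteq\C^s$ of codimension $c$. We obtain a resolution of the
extension by zero of $L^\vee|_{\Lambda\cap T}$, in degrees $0,\dots,s$. Its terms
are sums of constant sheaves on closed convex polyhedra containing no line. Such
a polyhedron is either compact, or homeomorphic to a closed half-space, so it has
no compactly supported cohomology in positive degrees. Hence
$H^m_c(\Lambda\cap T,L^\vee)=0$ for $m>s$. By Poincar\'e duality,
\[
H^j(\Lambda\cap T,L)=0\qquad\text{for }j<s-2c.
\]
A nonzero term of \eqref{eq:leray} with $j+c=q$ therefore requires
$s\le j+2c\le2q$.
\end{proof}

\begin{lem}\label{lem:fibered}
Let $W\subseteq V$ be a subspace of dimension $s$. Suppose the hyperplanes of
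$\supp t$ not containing $W$ cut out exactly $s$ distinct hyperplanes of $W$, and
that these are independent. Then $G^q(V,t)=0$ for $2q<s$.
\end{lem}

\begin{proof}
Let $\B\supseteq\supp t$. For each flat $Y$ of $\B$ with $Y+W\ne V$, choose a
hyperplane containing $Y+W$. These hyperplanes define an arrangement in $V/W$,
with complement $N$. Let $\B'$ be $\B$ together with these hyperplanes.

The fibers of $X(\B')\to N$ are complements of affine arrangements in translates
of $W$. A flat $Y$ of $\B$ meets every such translate transversally if $Y+W=V$,
and meets none of them otherwise. The arrangement at infinity is constant. By
Thom's isotopy lemma, as in \cite{Ra}, the map is a locally trivial fibration.
Distinct hyperplanes remain distinct in each fiber, so the fibers have the form
$T'$ of Lemma~\ref{lem:product}. The Leray spectral sequence gives
$H^q(X(\B'),\kk_t)=0$ for $2q<s$. The arrangements $\B'$ are cofinal, and the
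lemma follows.
\end{proof}

\subsection{Detecting a class by its germs}

\begin{lem}\label{lem:lefschetz}
Let $q\ge1$, and let $\Pi\subseteq V$ be a complex linear subspace of dimension
$q+1$, not necessarily defined over $K$. Suppose $\G^b$ vanishes on
$\Pi\setminus\{0\}$ for all $b<q$. Then every nonzero $\xi\in G^q(V,t)$ has
$\xi_y\neq0$ for some $y\in\Pi\setminus\{0\}$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the unit sphere of $\Pi$. For each nonempty $\B\supseteq\supp t$,
we claim that the restriction map
\[
H^q(X(\B),\kk_t)\longrightarrow\mathbb H^q(\Sigma,Rj_{\B*}\kk_t)
=\varinjlim_{N}H^q(N\cap X(\B),\kk_t)
\]
is injective. Here $N$ runs over the open neighborhoods of $\Sigma$ in $V$. Each
such $N$ contains the unit sphere of a $(q+1)$-plane $\Pi'$ which is generic for
$\B$. This plane has projective dimension $q$. By the Lefschetz theorem of Hamm
and L\^e \cite{HL}, restriction to $\Pi'\cap X(\B)$ is injective on $H^q$. Since
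$\Pi'\cap X(\B)$ deformation retracts onto its intersection with the unit sphere,
the claim follows.

Now pass to the limit over $\B$. Cohomology of the compact space $\Sigma$
commutes with direct limits of sheaves. So the limit of the targets is the
abutment of a spectral sequence with $E_2^{a,b}=H^a(\Sigma,\G^b)$. By hypothesis,
this abutment is $H^0(\Sigma,\G^q)$ in degree $q$.
\end{proof}

\subsection{The rank bound}

\begin{prop}\label{prop:generic}
If $G^q(V,t)\ne0$, then $\rho(t)\le C(q)$.
\end{prop}

\begin{proof}
We use induction on $q$, for all $V$ and $t$ at once. If $G^0(V,t)\ne0$, then $t$
is trivial. For $q\ge1$, note that
\[
C(q)=C(q-1)+1+q+2\kappa q .
\]
Suppose $\rho(t)>C(q)$ and $0\ne\xi\in G^q(V,t)$.

Let $Y_0$ be the intersection of $C(q-1)+1$ independent hyperplanes of $\supp t$.
Then $\dim Y_0\ge q+1$. For $y\in Y_0$, we have
$\rho(t_{\langle y\rangle})>C(q-1)$. By \eqref{eq:stalk} and induction, $\G^b$
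vanishes on $Y_0$ for $b<q$.

Since $K$ is countable, there is a complex $(q+1)$-plane $\Pi\subseteq Y_0$ which
meets every $K$-subspace of codimension greater than $q$ in $Y_0$ only at the
origin. By Lemma~\ref{lem:lefschetz}, $\xi_y\ne0$ for some
$y\in\Pi\setminus\{0\}$. The subspace $Y=\langle y\rangle$ then satisfies
\[
\codim_V Y\le C(q-1)+1+q .
\]

Consequently, the hyperplanes of $\supp t$ not containing $Y$ cut out an
arrangement of rank greater than $2\kappa q$ in $Y$. By Lemma~\ref{lem:sg}, it
has $2q+1$ independent members whose intersection $Z$ lies in no other member.
Applying Lemma~\ref{lem:fibered} to $V/Z$, with $W=Y/Z$, we find
$G^q(V/Z,t_Z)=0$. This contradicts Lemma~\ref{lem:closed}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
As $H^q(X,\kk_t)$ is finite-dimensional, it suffices to treat one class $\xi$.
Consider the finite unions $Z$ of subspaces such that $\xi$ vanishes on
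$X\setminus Z$. The space $V$ is one of them. Since the Zariski topology is
Noetherian, we may choose a minimal one. Let $\Lambda$ be an irreducible
component of $Z$, of codimension $c$, and let $Z'$ be the union of the others. By
minimality, $\Lambda$ meets $X$.

The Gysin sequence shows that the restriction of $\xi$ to $X\setminus Z'$ is the
image of a class
\[
\eta\in H^{q-2c}\big((\Lambda\cap X)\setminus Z',\kk_t\big).
\]
Suppose $2c>q$, or $\rho(t^\Lambda)>C(q-2c)$. Then
$G^{q-2c}(\Lambda,t^\Lambda)=0$, by Proposition~\ref{prop:generic} in the second
case. So $\eta$ vanishes after removing a finite union $D$ of hyperplanes of
$\Lambda$. Gysin maps commute with restriction to open sets, so $\xi$ vanishes on
$X\setminus(Z'\cup D)$. This contradicts the minimality of $Z$.
\end{proof}

\section{The second characteristic varieties}

\subsection{Characters of large rank}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
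Let $\mathcal E$ be the set of hyperplanes $\Lambda\notin\A$ with $t^\Lambda=1$.
We first identify $\mathcal E$ with the set of cone partitions in the statement.
We work with defining forms, in $V^*$.

Given $\Lambda=\ker e\in\mathcal E$, group the hyperplanes of $\supp t$ according
to their intersection with $\Lambda$. Each block has product $1$, and therefore
at least two elements. So it spans a plane containing $e$. Distinct blocks span
distinct planes, and there is more than one block because $\rho(t)>2$. Any two of
these planes meet exactly in $\C e$. As $\Lambda\notin\A$, we have a cone
partition, and it determines $\Lambda$.

Conversely, the blocks of a cone partition span planes which meet pairwise in
lines. Such planes either lie in a common $3$-space, or contain a common line.
Since $\rho(t)>3$, they contain a common line $\C e$. This line is defined over
$K$, and $\Lambda=\ker e$ is not in $\A$. The blocks are then the groups of
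hyperplanes having the same intersection with $\Lambda$. So
$\Lambda\in\mathcal E$ when each block has product $1$. In particular,
$\mathcal E$ is finite.

Let $Z$ be the union of the sets $\Lambda\cap X$, for $\Lambda\in\mathcal E$.
Consider the exact sequence
\[
H^1(X\setminus Z,\kk_t)\to H^2_Z(X,\kk_t)\to H^2(X,\kk_t)\to
H^2(X\setminus Z,\kk_t).
\]
The first group vanishes, by Theorem~\ref{thm:support} for $\A\cup\mathcal E$ and
$q=1$. For $\A$ and $q=2$, the only subspaces allowed by
Theorem~\ref{thm:support} are the members of $\mathcal E$, so the last map is
zero. Finally, the singular locus of $Z$ has codimension at least $2$ in $X$, and
so
\[
H^2_Z(X,\kk_t)\cong\bigoplus_{\Lambda\in\mathcal E}H^0(\Lambda\cap X,\kk_t)
\cong\kk^{\mathcal E}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:milnor}]
The Milnor fiber is an $n$-fold cyclic cover of $U$. For $\zeta^n=1$, the
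$\zeta^{\pm1}$-eigenspace of $H^2(F,\C)$ is $H^2(U,\C_t)$, where all $t_H=\zeta$.
Let $\zeta\ne1$. Since $X\cong U\times\C^*$ and $H^1(X,\C_t)=0$, we have
$H^2(U,\C_t)\cong H^2(X,\C_t)$. By Theorem~\ref{thm:two}, its dimension is the
number of cone partitions $\mathsf P$ of $\A$ with $\zeta^{g(\mathsf P)}=1$. Each
$g(\mathsf P)$ divides $n$, and the formula follows.
\end{proof}

\subsection{Ten hyperplanes in $\C^4$}

\begin{example}\label{ex:ten}
Let $\epsilon=\pm1$, and let $a,b,c$ be general rational numbers. The arrangement
$\A_\epsilon$ consists of the four coordinate hyperplanes and the six hyperplanes
$H_k=\{v_k\cdot x=0\}$, for $k\in\mathbb Z/6$, where
\[
\begin{array}{lll}
v_0=(1,1,1,1), & v_1=(a,1,1,a), & v_2=(a,b,1,ab),\\
v_3=(a,b,c,abc), & v_4=(\epsilon,b,c,\epsilon bc), & v_5=(\epsilon,\epsilon,c,c).
\end{array}
\]
Let $t$ be $-1$ on the coordinate hyperplanes, and $1$ on the $H_k$. We claim
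that $\A_1$ and $\A_{-1}$ have the same labeled lattice, whereas
\[
\dim H^2(X(\A_1),\C_t)=1,\qquad \dim H^2(X(\A_{-1}),\C_t)=0 .
\]

\emph{The lattice.} We must check that the same minors of the matrix with rows
$v_k$ vanish identically in $a,b,c$, for both signs. Shifting $k$ cyclically
preserves each family, up to reparametrization, rescaling of rows and columns,
and a cyclic permutation of $x_1,x_2,x_3$. The rows $v_0,\dots,v_3$ do not
involve $\epsilon$, and they are independent. Up to a shift, three sets of rows
remain.
\begin{itemize}
\item Rows $0,2,4$. The minors in columns $123$ and $134$ equal $\pm1$ at
$a=b=c=0$. The coefficient of $c$ in the minor $124$ is $\epsilon b(b-a)$. The
coefficient of $a$ in the minor $234$ is $b(b-c)$.
\item Rows $0,1,2,4$. The determinant equals $\pm1$ at $a=b=c=0$.
\item Rows $0,1,3,4$. They span the same space as $(1,0,0,1)$, $(0,1,1,0)$,
$(1,0,0,bc)$ and $(0,b,c,0)$, which are independent.
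\end{itemize}
So the lattices agree, and any four of the $H_k$ are independent.

\emph{The cohomology.} We work in $\PP^3$, and apply \eqref{eq:leray} to the
torus $T=\{x_1x_2x_3x_4\ne0\}$. The local system $L=\C_t$ is the sign system of
the double cover $\widetilde T=\{w^2=x_1x_2x_3x_4\}$, where $w$ has weight $2$.
We have $H^*(T,L)=0$. Each $H_k\cap T$ is the complement of four generic lines.
So $H^j(H_k\cap T,L)$ has dimension $1$ for $j=2$, and vanishes otherwise.

For $j=1,2,3$, let $D_j$ be the line $x_j+x_4=0$ in $H_0$. Then $L$ is trivial on
$D_j\cap T$. The complement of $D_j$ in $H_0\cap T$ is a product of two
twice-punctured lines, and has no first cohomology with coefficients in $L$. So
the Gysin map $H^0(D_j\cap T,L)\to H^2(H_0\cap T,L)$ is an isomorphism. Fix a
generator $\delta$ of the target, and let $e_j$ be its preimage.

Let $\sigma_j(s)$ multiply $x_j$, $x_4$ and $w$ by $s^{-1}$. This is an action of
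$\C^*$ on the pair $(T,L)$. It preserves $D_j$, and fixes $e_j$ because $\C^*$ is
connected. Put $g_0=1$ and $g_k=\sigma_{j}(s_k)g_{k-1}$, where
$j\equiv k \pmod 3$ and
\[
(s_1,\dots,s_6)=(a,\,b,\,c,\,\epsilon/a,\,\epsilon/b,\,\epsilon/c).
\]
Then $g_kH_0=H_k$ and $H_{k-1}\cap H_k=g_{k-1}D_j=g_kD_j$. The element $g_6$ is
the identity on $T$, and acts on $L$ by $\epsilon$.

Each of the other lines $H_k\cap H_l$ meets the coordinate planes in four
distinct points, so $L$ is nontrivial on it. Hence $E_2^{0,2}$ is the only
nonzero term of total degree at most $2$. It has a basis consisting of the six
classes $g_{k-1}e_j=g_ke_j$, and
\[
d_2(g_ke_j)=\pm(g_k\delta-g_{k-1}\delta),\qquad g_6\delta=\epsilon\delta .
\]
The kernel of $d_2$ has dimension $1$ if $\epsilon=1$, and is zero if
$\epsilon=-1$. The differential $d_3$ has target $H^3(T,L)=0$. Passing from $U$
to $X\cong U\times\C^*$ proves the claim.

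The components of $V^2_1$ through the identity are combinatorial. Thus $t$ lies
on a translated component of $V^2_1(\A_1)$ which is absent from
$V^2_1(\A_{-1})$.
\end{example}

\section{Concluding remarks}

We end with some problems left open by these results.

\begin{question}
Does Theorem~\ref{thm:support} hold with $4q$ in place of $C(q)$?
\end{question}

By Example~\ref{ex:d4}, this would be optimal. Our bound is quadratic because the
subspace $Y_0$ in Proposition~\ref{prop:generic} must have codimension large
enough to kill the germs in all lower degrees.

\begin{question}
What is the least $r$ such that $b_2(F)$ is combinatorially determined for all
arrangements of rank at least $r$?
\end{question}

Corollary~\ref{cor:milnor} gives $r\le42$. Example~\ref{ex:ten} gives no lower
bound, since its character is trivial on six of the hyperplanes. In rank $3$, the
question is equivalent to the corresponding one for $b_1(F)$.

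\begin{question}[\cite{Su}]
Are the varieties $V^1_d(\A)$ combinatorially determined?
\end{question}

Example~\ref{ex:ten} shows that any proof would have to use a feature of degree
one which is already lost in degree two.

\begin{thebibliography}{99}

\bibitem{Ar} D.~Arapura, \emph{Geometry of cohomology support loci for local
systems I}, J. Algebraic Geom. 6 (1997), 563--597.

\bibitem{BO} S.~Bloch, A.~Ogus, \emph{Gersten's conjecture and the homology of
schemes}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974), 181--201.

\bibitem{BE} W.~Bonnice, M.~Edelstein, \emph{Flats associated with finite sets in
$P^d$}, Nieuw Arch. Wisk. 15 (1967), 11--14.

\bibitem{CDO} D.~Cohen, A.~Dimca, P.~Orlik, \emph{Nonresonance conditions for
arrangements}, Ann. Inst. Fourier 53 (2003), 1883--1896.

\bibitem{CO} D.~Cohen, P.~Orlik, \emph{Arrangements and local systems}, Math.
Res. Lett. 7 (2000), 299--316.

\bibitem{DSW} Z.~Dvir, S.~Saraf, A.~Wigderson, \emph{Improved rank bounds for
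design matrices and a new proof of Kelly's theorem}, Forum Math. Sigma 2 (2014),
e4.

\bibitem{EPS} N.~Elkies, L.~Pretorius, K.~Swanepoel, \emph{Sylvester--Gallai
theorems for complex numbers and quaternions}, Discrete Comput. Geom. 35 (2006),
361--373.

\bibitem{FY} M.~Falk, S.~Yuzvinsky, \emph{Multinets, resonance varieties, and
pencils of plane curves}, Compositio Math. 143 (2007), 1069--1088.

\bibitem{GK} J.~Geelen, M.~Kroeker, \emph{A Sylvester--Gallai-type theorem for
complex-representable matroids}, arXiv:2212.03307.

\bibitem{HL} H.~Hamm, D.~T.~L\^e, \emph{Un th\'eor\`eme de Zariski du type de
Lefschetz}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973), 317--355.

\bibitem{Ha} S.~Hansen, \emph{A generalization of a theorem of Sylvester on the
lines determined by a finite point set}, Math. Scand. 16 (1965), 175--180.

\bibitem{KS} N.~Kayal, S.~Saraf, \emph{Blackbox polynomial identity testing for
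depth 3 circuits}, Proc. 50th FOCS (2009), 198--207.

\bibitem{Li} A.~Libgober, \emph{Eigenvalues for the monodromy of the Milnor
fibers of arrangements}, in: Trends in Singularities, Birkh\"auser, 2002,
141--150.

\bibitem{OT} P.~Orlik, H.~Terao, \emph{Arrangements of Hyperplanes}, Springer,
1992.

\bibitem{PS} S.~Papadima, A.~Suciu, \emph{The Milnor fibration of a hyperplane
arrangement: from modular resonance to algebraic monodromy}, Proc. London Math.
Soc. 114 (2017), 961--1004.

\bibitem{PY} J.~V.~Pereira, S.~Yuzvinsky, \emph{Completely reducible
hypersurfaces in a pencil}, Adv. Math. 219 (2008), 672--688.

\bibitem{Ra} R.~Randell, \emph{Lattice-isotopic arrangements are topologically
isomorphic}, Proc. Amer. Math. Soc. 107 (1989), 555--559.

\bibitem{SS} N.~Saxena, C.~Seshadhri, \emph{From Sylvester--Gallai configurations
to rank bounds: improved blackbox identity test for depth-3 circuits}, J. ACM 60
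(2013), Art.~33.

\bibitem{Su} A.~Suciu, \emph{Translated tori in the characteristic varieties of
complex hyperplane arrangements}, Topology Appl. 118 (2002), 209--223.

\bibitem{Su2} A.~Suciu, \emph{Profinite completions and cohomology jump loci},
arXiv:2609.38675.

\bibitem{XYZ} B.~Xie, C.~Yu, Z.~Zheng, \emph{Monodromy eigenvalues of Milnor
fibers for line arrangements}, arXiv:2609.06416.

\end{thebibliography}

\end{document}
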